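\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{problem}{Problem}
\newtheorem{openprob}{Open Problem}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathcal{C}}

\begin{document}

\title{\textbf{Stable intersection of typical affine Cantor sets}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the middle Cantor sets $C_\alpha$ and $C_\beta$ have stable intersection on an open, dense, full measure subset of the region where their dimensions add up to more than one, whatever their thicknesses. For these pairs, $C_\alpha-sC_\beta$ is the closure of its interior for every $s\neq0$. This answers a question of Pourbarat. Up to a translation, the same holds for affine Cantor sets of any given combinatorial types, which proves the conjecture of Palis in the affine case. Exceptional pairs exist, even when the logarithms of the slopes are incommensurable.
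\end{abstract}

\section{Introduction}

When a homoclinic tangency of a surface diffeomorphism is unfolded, tangencies persist if two regular Cantor sets meet and keep meeting after perturbation (see [N] and [PT]). The same property produces intervals in the arithmetic difference
$$K-K'=\big\{t\in\R\mid K\cap(K'+t)\neq\emptyset\big\}.$$
Palis conjectured that, generically, this set either has Lebesgue measure zero or contains an interval. The question was also raised within the class of affine Cantor sets (see [Pa] and [PT]). Moreira and Yoccoz [MY] proved the conjecture for regular Cantor sets. Their perturbations use an unbounded number of independent parameters, which a finite dimensional family does not have, and the affine case has remained open (see [GLW]).

We first fix the terminology. Let $K_1,\dots,K_r$ be disjoint compact intervals, numbered from left to right, and let $\psi$ be a $C^{1+\epsilon}$ expanding map defined near their union. Assume that each $\psi(K_i)$ is the convex hull of some of the $K_j$, and that the transitions $\psi(K_i)\supset K_j$ are mixing. The maximal invariant set $K$ of $\psi$ in $\bigcup K_i$ is a \emph{regular} Cantor set. It is \emph{affine} if $\psi$ is affine near each $K_i$. Its \emph{combinatorial type} consists of the transitions and the signs of $D\psi$. The endpoints of the $K_i$ identify the affine Cantor sets of one type with an open subset of $\R^{2r}$, which carries Lebesgue measure.

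\textbf{Definition.} For $p>2$ and $\alpha=1-2/p$, the \emph{middle-$\alpha$ Cantor set} is
$$C_\alpha:=\Big\{\sum_{i\ge1}a_ip^{-i}\ \Big|\ a_i\in\{0,p-1\}\Big\}.$$
Its Hausdorff dimension is $HD(C_\alpha)=\log2/\log p$ and its Newhouse thickness is $\tau(C_\alpha)=1/(p-2)$.

Two regular Cantor sets of one type are close in the $C^{1+\epsilon}$ topology if their intervals are close, their maps are $C^1$ close, and the H\"older exponents and constants of the derivatives are close.

\textbf{Definition.} $K$ and $K'$ have \emph{stable intersection} if $\widetilde K\cap\widetilde K'\neq\emptyset$ for all regular Cantor sets $\widetilde K,\widetilde K'$ close to them. They have \emph{stable intersection at every scale} if, for every $s\ne0$, the numbers $t$ such that $K$ and $sK'+t$ have stable intersection are dense in $K-sK'$.

These numbers $t$ form an open set. So the second property implies that $K-sK'$ is the closure of its interior for every $s\neq0$.

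The following results are known, where $D:=HD(K)+HD(K')$.

I) If $D<1$, then $K-sK'$ has measure zero for every $s$ (see [PT]).

II) Linked Cantor sets with $\tau(K)\tau(K')>1$ have stable intersection (see [N], and [M] for an extension). Affine examples beyond the thickness tests are given in [HMP] and [P2].

III) Pourbarat [P1] constructed a recurrent compact set, and hence stable intersections, for one pair of middle Cantor sets with $\tau(C_\alpha)\tau(C_\beta)=0.980\ldots$

IV) For almost every pair of middle Cantor sets with $D>1$, the difference has positive measure (see [So], and [SS] for bounds on the exceptions).

V) Takahashi [T1], [T2] created intervals in sums of self-similar Cantor sets with $D>1$ by small self-similar perturbations. These perturbations are not confined to the original combinatorial type.

The first problem below closes [P1]. The second is the affine conjecture of Palis, in the strong form proved in [MY] for regular Cantor sets.

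\begin{problem}
Does stable intersection hold on an open and dense subset of
$$\Omega:=\big\{(C_\alpha,C_\beta)\mid HD(C_\alpha)+HD(C_\beta)>1,\ \ \tau(C_\alpha)\tau(C_\beta)<1\big\}\,?$$
\end{problem}

\begin{problem}
Does a generic pair of affine Cantor sets of given types with $D>1$ have stable intersection after a translation?
\end{problem}

We answer both affirmatively, on sets which are open, dense and of full measure, and we obtain stable intersection at every scale (Theorems 2 and 3). Both answers come from a result on one-parameter families (Theorem 1). In particular, for \emph{every} $\alpha$, the exceptional $\beta$ with $D\ge D_0>1$ form a set of packing dimension at most $2-D_0$. The paper is organized as follows.

In Section 2, we recall the recurrence criterion of [MY] and a theorem of Shmerkin [Sh], which is the only deep result that we quote.

In Section 3, we show that for most parameters the finite digit sums of $K-sK'$ form no heavy isolated cluster, for any $s$. The proof is modelled on the counting argument of Erd\H os [E] and Kahane [K], with clusters playing the role of near-integers.

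In Section 4, we deduce that suitable magnifications of the natural measure on $K-sK'$ converge to Lebesgue measure.

In Section 5, we construct recurrent compact sets, prove the theorems and exhibit exceptional pairs.

\section{Basic definitions}

We write $I(t,r):=[t-r,t+r]$. The letters $C$ and $c$ denote positive constants which may change from line to line.

Let $p>1$ and let $A\subset\R$ be finite with $\#A\ge2$. We call
$$K(p,A):=\Big\{\sum_{i\ge1}a_ip^{-i}\ \Big|\ a_i\in A\Big\}$$
a \emph{homogeneous Cantor set} with base $p$ if the maps $f_a(x)=(x+a)/p$, $a\in A$, send its convex hull to disjoint intervals. Its dimension is $\log\#A/\log p<1$. Since the sets $a+K(p,A)$ are disjoint, digits $a_i,a_i'\in A$ satisfy
\begin{equation}\label{sep}
\Big|\sum_{i_0\le i\le k}(a_i-a_i')p^i\Big|\ge cp^k\qquad\text{whenever } a_k\ne a_k'.
\end{equation}
Grouping the digits in blocks presents the same set with base $p^l$, for any $l\ge1$. The set $-K(p,A)=K(p,-A)$ is homogeneous too.

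Let $K=K(p,A)$ and $K'=K(q,B)$ be homogeneous Cantor sets, with maps $f_a$ and $f_b'$. A point $(s,t)\in(0,\infty)\times\R$ represents the relative configuration $(K,sK'+t)$. As in [HMP] and [P1], the renormalization \emph{operators} are the maps
\begin{equation}\label{op}
T(s,t)=\big(sp^Nq^{-J},\ p^N(t-x+sy)\big),\qquad x=\sum_{i=1}^Na_ip^{-i},\quad y=\sum_{j=1}^Jb_jq^{-j},
\end{equation}
where $N\ge1$, $J\ge0$, $a_i\in A$ and $b_j\in B$. They are closed under composition.

\textbf{Definition.} The \emph{basin} of a compact set $\LL\subset(0,\infty)\times\R$ is the open set of points which some operator sends into the interior $\LL^\circ$. The set $\LL$ is \emph{recurrent} if it lies in its basin. It is \emph{full} if $\LL^\circ$ meets $\{s\}\times\R$ for every $s\in[1,q]$.

By \eqref{op}, the basin of a full set meets $\{s\}\times\R$ for every $s>0$. The next proposition is the criterion of [MY, Subsection 2.3]. We include the short proof for the form that we need.

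\begin{proposition}\label{MY}
Let $(s,t)$ lie in the basin of a recurrent compact set $\LL$, and let $g,g'$ be affine maps with $g^{-1}\circ g'(x)=sx+t$. Then $g(K)\cap g'(K')\ne\emptyset$, and this remains true after a small $C^{1+\epsilon}$ perturbation of $g$, $g'$, the $f_a$ and the $f_b'$. Moreover, the hypothesis on $(s,t)$ and $\LL$ persists under small changes of the bases and digits, and so does fullness.
\end{proposition}

\noindent\textbf{Proof.} By compactness, there are finitely many operators and a compact set $\LL_1\subset\LL^\circ$ such that each point of $\LL\cup\{(s,t)\}$ is sent into $\LL_1$ by one of them. This gives the persistence of the hypothesis. Fullness persists because the projection of $\LL^\circ$ to the $s$-axis is open.

Consider a perturbation of $C^1$ size $\delta$, marked by tildes. Let $G=\tilde g\circ\tilde f_{a_1}\circ\dots\circ\tilde f_{a_n}$, and let $G'$ be a similar composition for the second set. By the H\"older bound, the oscillations of $\log|DG|$ and $\log|DG'|$ are at most $C\sum_{i\ge0}\min(\delta,\vartheta^i)$ for some $\vartheta<1$. This tends to zero with $\delta$, uniformly in the words. Define the configuration of $(G,G')$ to be that of their tangent affine maps at fixed base points. If it lies near $\LL\cup\{(s,t)\}$, then appending the digits of one of our finitely many operators $T$ changes it by $T$, up to an error which tends to zero with $\delta$. So, for small $\delta$, we can append digits forever and keep the configuration in $\LL$. Then $\tilde g(\widetilde K)$ and $\tilde g'(\widetilde K')$ are at distance $O(|DG|)\to0$, and therefore they meet. $\Box$

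\medskip
Next we sort the digits of $K$ and $sK'$ by size. For $s>0$ and $k\in\Z$, let $j_k$ be the least integer $j$ with $sq^j\ge p^k$. \emph{Level} $k$ consists of the digit $a_k\in A$ and the digits $b_j\in B$ with $j_k\le j<j_{k+1}$. Let $W_{m,n}$ be the set of \emph{words}, that is, of choices of all the digits in levels $m,\dots,n-1$. For $w\in W_{m,n}$, put
$$z(w):=\sum_{m\le i<n}a_ip^i-s\sum_{j_m\le j<j_n}b_jq^j .$$
Let $\nu^s_{m,n}$ be the law of $z(w)$ when the digits are independent and uniform; here $m=-\infty$ is allowed. Uniformly in $s$, we have
\begin{equation}\label{size}
|z(w)|\le Cp^n,\qquad C^{-1}p^{D(n-m)}\le\#W_{m,n}\le Cp^{D(n-m)} .
\end{equation}
Also $\nu^s_{m,n}=\nu^s_{m,k}*\nu^s_{k,n}$ and $\nu^{qs}_{m,n}=\nu^s_{m,n}$, and dilation by $p^k$ carries $\nu^s_{m,n}$ to $\nu^{sp^k}_{m+k,n+k}$.

Let $\mu_s$ be the law of $x-sy$, where $x\in K$ and $y\in K'$ have independent uniform digits. For $1\le s<q$ we have $\mu_s=\nu^s_{-\infty,0}$.

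\begin{proposition}[{Shmerkin [Sh, Theorem 7.2 and Lemma 1.7]}]
Suppose that $D\ge1$ and $\log q/\log p\notin\mathbb Q$. For every $s>0$ and $\e>0$ there is $C$ such that $\mu_s(I(t,r))\le Cr^{1-\e}$ for all $t\in\R$ and $r>0$.
\end{proposition}

We need this uniformly in $s$. By Baire's theorem, one constant works for all $s$ in some open subinterval of $(1,q)$. By irrationality, every $s>0$ is brought into that interval by a factor $p^kq^j$ with $k\geq0$ bounded. Since $\nu^s_{-\infty,-k}$ is a convolution factor of $\nu^s_{-\infty,0}$, the estimate holds for all the measures $\nu^s_{-\infty,0}$ with one constant. By \eqref{size} and scaling, under the same hypotheses,
\begin{equation}\label{frost}
\nu^s_{m,n}\big(I(t,p^m)\big)\le C_\e\, p^{-(1-\e)(n-m)}\qquad\text{for all } s,\ t\text{ and } m\le n .
\end{equation}

\section{Counting clusters}

Our aim is the following property. It concerns scale $1$, which may be far below the size $p^m$ of the smallest digits involved.

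\textbf{Definition.} The pair $(K,K')$ is \emph{diffuse} if there are $\e,\theta\in(0,1)$, $R>1$ and an infinite set $\mathcal N\subset\mathbb N$ such that
\begin{equation}\label{diff}
\nu^s_{m,n}\big(I(t,1)\big)\le(1-\theta)\,\nu^s_{m,n}\big(I(t,R)\big)+2p^{-(1+\e)n}
\end{equation}
for all $n\in\mathcal N$, $0\le m\le\e n$, $s>0$ and $t\in\R$.

By a \emph{family} we mean homogeneous Cantor sets $K'_u=K(e^u,B(u))$, where $u$ ranges over an interval $U$ and the digits, whose number $\#B$ is fixed, are $C^1$ functions of $u$. The set $K$ stays fixed, and $D(u):=HD(K)+HD(K'_u)$. Words record the labels of the digits, so that one word can be evaluated at different parameters.

Given $\e,\theta,R$, we call $(u,s,t)$, with $1\le s<e^u$, an \emph{$(m,n)$-cluster} if the measure $\nu=\nu^s_{m,n}$ of the pair $(K,K_u')$ satisfies
\begin{equation}\label{cluster}
\nu\big(I(t,1)\big)\ge p^{-(1+\e)n}\qquad\text{and}\qquad\nu\big(I(t,1)\big)\ge(1-\theta)\,\nu\big(I(t,R)\big).
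\end{equation}

\begin{lemma}\label{count}
Suppose that $U$ is compact and $1<D(u)\le1+\delta$ on $U$, where $\delta<1$. There is $\e\in(0,\delta/10)$ such that $\{u\in U\mid u/\log p\notin\mathbb Q\}$ is a countable union of sets $V$ with the following property. For some $\theta\in(0,1)$ and $R>1$, all large $n$ and all $0\le m\le\e n$, the set
$$\big\{(u,t)\in V\times\R\mid (u,s,t)\text{ is an $(m,n)$-cluster for some } s\big\}$$
meets at most $p^{(1+2\delta)n}$ rectangles of the grid with sides $p^{-n}\times1$.
\end{lemma}

\noindent\textbf{Proof.} We show that one well chosen word of a cluster nearly determines $u$, $s$ and $t$. In this proof, $c$, $C$, the $C_i$ and $M$ depend only on $K$ and the family. The constants in \eqref{sep} and \eqref{size} are uniform on $U$.

Put $\kappa=\kappa(u):=D(u)-1$ and $\kappa_0:=\min_U\kappa>0$. Let $\eta>0$ be a small number, to be fixed in Step 3. Choose $\e<\delta/10$ and $\theta$ with
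\begin{equation}\label{eta}
16\e/\kappa_0+4\theta/(1-\theta)<\eta .
\end{equation}
Take $C_0$ such that $1+|z(v)|\le C_0p^k$ for all $v\in W_{m,k}$ with $0\le m\le k$. Let $V_h$ be the set of $u\in U$ with $u/\log p\notin\mathbb Q$ such that
\begin{equation}\label{Vh}
\#\big\{v\in W_{k-h,k}\mid |z(v)-t|\le C_0p^{k-h}\big\}\le p^{(\kappa+\e)h}\qquad\text{for all } s,\ t,\ k .
\end{equation}
By \eqref{size} and \eqref{frost}, applied with $\e/2$, each $u$ with $u/\log p\notin\mathbb Q$ lies in $V_h$ for all large $h$. It therefore suffices to treat $V=V_h$ with $\log_p(2M)\le\kappa_0h/4$, where $M$ is given in Step 2. The number $R$ will depend on $h$, and is chosen in Step 3.

\smallskip
\textbf{Step 1. Choice of a word.} Let $(u,s,t)$ be a cluster with $u\in V$, and let
$$\CC:=\{w\in W_{m,n}\mid|z(w)-t|\le1\}.$$
Write $w_{k,l}$ for the part of $w$ in levels $k,\dots,l-1$. For $w\in\CC$, put $t_k:=t-z(w_{k,n})$ and
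$$\CC_k:=\{v\in W_{m,k}\mid|z(v)-t_k|\le1\},\qquad\CC_k^+:=\{v\in W_{m,k}\mid|z(v)-t_k|\le R\}.$$
The \emph{top} of $v\in W_{m,k}$ is $v_{k-h,k}$. The top of any $v\in\CC_k$ satisfies
\begin{equation}\label{top}
|z(v_{k-h,k})-t_k|\le C_0p^{k-h}.
\end{equation}
We call $k\in(m,n]$ \emph{good} for $w$ if $k\ge m+h$ and

(a) $\#\CC_k^+\le\frac54\#\CC_k$,

(b) every subset of $\CC_k$ with at least half of its elements has more than $M$ different tops.

\noindent Otherwise $k$ is \emph{bad}. We claim that, for large $n$, some $w\in\CC$ has at most $\eta n$ bad values of $k$.

Choose $w$ uniformly in $\CC$. Given $w_{k,n}$, the word $w_{m,k}$ is uniform in $\CC_k$. Summing over the values of $w_{k,n}$ and using \eqref{cluster}, we get
$$\mathbb E\,\frac{\#\CC_k^+-\#\CC_k}{\#\CC_k}\le\frac{\nu(I(t,R))-\nu(I(t,1))}{\nu(I(t,1))}\le\frac\theta{1-\theta}.$$
So, for each $k$, (a) fails with probability at most $4\theta/(1-\theta)$.

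For (b) we use Shannon entropy $H$ in base $p$. By \eqref{Vh} and \eqref{top}, the top of a uniform element of $\CC_k$ takes at most $p^{(\kappa+\e)h}$ values, so its entropy is at most $(\kappa+\e)h$. If (b) fails, then at most $M$ values carry half of the probability, and this entropy is at most
$$\log_p(2M)+(\kappa+\e)h/2\le(\kappa+\e)h-\kappa_0h/4 .$$
Let $F$ be the expected number of $k\in[m+h,n]$ at which (b) fails. Each level has bounded entropy, and all but $2h$ levels belong to exactly $h$ of the windows $[k-h,k)$. The chain rule gives
$$h\log_p\#\CC-Ch^2\le\sum_{k=m+h}^nH(w_{k-h,k}\mid w_{k,n})\le(\kappa+\e)hn-\frac{\kappa_0h}4F .$$
By \eqref{size} and \eqref{cluster},
$$\log_p\#\CC\ge D(u)(n-m)-(1+\e)n-C\ge(\kappa-3\e)n-C.$$
Hence $F\le16\e n/\kappa_0+Ch$, and the claim follows from \eqref{eta}.

We attach to the cluster a \emph{code}. It consists of the sequence $(j_k)_{m\le k\le n}$, a word $w$ as in the claim, and its set of bad values.

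\smallskip
\textbf{Step 2. Two clusters with the same code.} Fix a code. Let $S$ be the set of parameters $\omega=(\sigma,u)$, where $\sigma=\log s$, of the clusters with this code. We write $z_\omega$ for $z$, and use the norms
$$\|(\sigma,u)\|_k:=\max\{|\sigma+j_ku|,\ |u|\}.$$
For $v\in W_{m,k}$ we have $z_\omega(v)=x_v-e^{\sigma+j_ku}g_v(u)$, where $x_v$ does not depend on $\omega$ and the functions $g_v$ are uniformly bounded in $C^1(U)$. On $S$ we have $p^k\le e^{\sigma+j_ku}\le Cp^k$. Therefore
\begin{equation}\label{lip}
|z_\omega(v)-z_{\tilde\omega}(v)|\le C_1p^k\|\omega-\tilde\omega\|_k\qquad(\omega,\tilde\omega\in S,\ v\in W_{m,k}).
\end{equation}
We claim that there is $L=L(h)\ge1$, independent of $R$, such that for good $k$ and $\omega,\tilde\omega\in S$,
\begin{equation}\label{rigid}
2C_1p^k\|\omega-\tilde\omega\|_k\le R-3\quad\Longrightarrow\quad\|\omega-\tilde\omega\|_k\le Lp^{-k}.
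\end{equation}

Mark the objects of the second cluster by tildes. The word $v_0=w_{m,k}$ lies in $\CC_k\cap\widetilde\CC_k$. If $v\in\CC_k$, then $|z_\omega(v)-z_\omega(v_0)|\le2$. So $|z_{\tilde\omega}(v)-z_{\tilde\omega}(v_0)|\le R-1$ by \eqref{lip}, and $v\in\widetilde\CC_k^+$. Thus $\CC_k\subset\widetilde\CC_k^+$, and likewise $\widetilde\CC_k\subset\CC_k^+$. By (a),
$$\#(\CC_k\setminus\widetilde\CC_k)\le\tfrac14\#\widetilde\CC_k\le\tfrac5{16}\#\CC_k .$$
By (b), the set $X:=\CC_k\cap\widetilde\CC_k$ has more than $M$ tops.

Say that $j\in[j_{k-h},j_k)$ is a \emph{splitting index} if there are $v,v'\in X$ whose $B$-digits differ at $j$ and agree at all larger indices. For such words,
$$z_\omega(v)-z_\omega(v')=x_v-x_{v'}-e^{\sigma+ju}\,\Gamma(u),\qquad\Gamma(u):=\sum_{j_m\le i\le j}\big(b_i(u)-b_i'(u)\big)e^{(i-j)u}.$$
On $U$ we have $|\Gamma|\ge c$ by \eqref{sep}, and $|d\Gamma/du|\le C$. So $\log|\Gamma|$ is $C_2$-Lipschitz. The difference $z(v)-z(v')$ lies in $[-2,2]$ both at $\omega$ and at $\tilde\omega$. Hence the two values of $e^{\sigma+ju}|\Gamma(u)|$ differ by at most $4$, and both are at least $cp^{k-h}$. Write $\omega-\tilde\omega=(\Delta\sigma,\Delta u)$ and take logarithms:
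\begin{equation}\label{split}
|\Delta\sigma+j\Delta u|\le C_2|\Delta u|+Cp^{h-k}.
\end{equation}

Fix an integer $\ell\ge2C_2+1$. Suppose that there are at most $\ell$ splitting indices. Then the $B$-digits of the tops of $X$ form at most $(\#B)^\ell$ strings. By \eqref{top} and \eqref{sep}, each of them allows at most $C_3$ strings of $A$-digits. We set $M:=C_3(\#B)^\ell$, which makes this impossible. So two splitting indices differ by at least $\ell$. Subtracting their inequalities \eqref{split} gives $|\Delta u|\le Cp^{h-k}$. Since $j_k-j\le Ch$, \eqref{split} also gives $|\Delta\sigma+j_k\Delta u|\le Chp^{h-k}$. This proves \eqref{rigid} with $L=Chp^h$.

\smallskip
\textbf{Step 3. The count.} Since $j_k-j_{k-1}$ is bounded, $\|\cdot\|_k\le C_4\|\cdot\|_{k-1}$. Put
$$R:=3+2C_1C_4pL.$$
By induction on $k$, we split $S$ into pieces of $\|\cdot\|_k$-diameter at most $Lp^{-k}$. The $\|\cdot\|_m$-diameter of $S$ is bounded, so $Cp^{2m}$ pieces suffice for $k=m$. A piece of step $k-1$ has $\|\cdot\|_k$-diameter at most $C_4pLp^{-k}$. If $k$ is good, it needs no subdivision, by \eqref{rigid}. If $k$ is bad, we cut it into at most $C_5:=\lceil C_4p\rceil^2$ pieces. Note that $C_5$ does not depend on $h$.

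We end with at most $Cp^{2\e n}C_5^{\eta n}$ pieces. On each of them, $u$ varies by at most $Lp^{-n}$. Since $|t-z_\omega(w)|\le1$, \eqref{lip} shows that $t$ varies by at most $2+C_1L$. So each piece accounts for at most $CL^2$ rectangles.

It remains to count the codes. The sequence $(j_k)$ is determined by the position of $(\sigma,u)$ relative to $O(n^2)$ lines $\sigma+ju=k\log p$, so it takes $O(n^4)$ values. For each value there are at most $Cp^{(1+\delta)n}$ words. The total number of rectangles is at most
$$CL^2n^4\,p^{(1+\delta+2\e)n}\,C_5^{\eta n}\sum_{i\le\eta n}\binom ni .$$
If $\eta$ is small enough in terms of $\delta$, $p$ and $C_5$, this is less than $p^{(1+2\delta)n}$ for large $n$. $\Box$

\medskip
For a typical $u$, Lemma \ref{count} leaves few values of $t$. We now set aside some digits of $K$ in order to avoid them. Splitting the digits into two convolution factors is a familiar device (see [SS]).

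\begin{proposition}\label{typical}
Suppose that $D(u)\ge D_0>1$ on $U$. For all $u$ outside a set of packing dimension at most $2-D_0$, the pair $(K,K_u')$ is diffuse when $K$ is presented with a suitable base $p^l$.
\end{proposition}

\noindent\textbf{Proof.} Fix $0<\delta<(D_0-1)/4$. It suffices to prove the bound $2-D_0+4\delta$. After covering $U$ by countably many intervals, we may assume that $U$ is compact and that there are integers $0<l_1<l$ with
$$1<\tfrac{l_1}{l}HD(K)+HD(K_u')\le1+\delta\qquad\text{on } U.$$
Let $A_1$ be the set of sums $\sum_{0\le i<l_1}a_ip^i$, and $A_2$ the set of sums $\sum_{l_1\le i<l}a_ip^i$. From now on we write $p$ for $p^l$. Then $K=K(p,A_1+A_2)$, both $K(p,A_i)$ are homogeneous Cantor sets, and
$$d:=HD\big(K(p,A_2)\big)\ge D_0-1-\delta.$$
We have $\nu^s_{m,n}=\nu'*\nu''$, where $\nu'$ is the corresponding measure of the pair $(K(p,A_1),K_u')$. By \eqref{sep}, for $m\ge0$ the measure $\nu''$ consists of $c$-separated atoms of mass $p^{-d(n-m)}$.

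Apply Lemma \ref{count} to $(K(p,A_1),K_u')$, and fix one of the sets $V$. Only countably many $u$ lie in none of them. Call a grid interval of length $p^{-n}$ \emph{heavy} if, for some $m\le\e n$, more than $p^{(d-\delta)n}$ of the rectangles counted in the lemma lie over it. There are at most $(n+1)p^{(1-d+3\delta)n}$ heavy intervals. The $u\in V$ which lie in a heavy interval for all large $n$ therefore form a countable union of sets of upper box dimension at most $1-d+3\delta\le2-D_0+4\delta$.

Take any other $u\in V$, and one of the infinitely many $n$ for which its interval is not heavy. Let $0\le m\le\e n$. By periodicity we may assume $1\le s<e^u$. The set $Z$ of $t'$ such that $(u,s,t')$ is a cluster is covered by $p^{(d-\delta)n}$ unit intervals. We split the integral
$$\nu^s_{m,n}\big(I(t,1)\big)=\int\nu'\big(I(t-x,1)\big)\,d\nu''(x).$$
By \eqref{cluster}, the points with $t-x\notin Z$ contribute at most $(1-\theta)\nu^s_{m,n}(I(t,R))+p^{-(1+\e)n}$. By \eqref{frost} for $\nu'$, the others contribute at most
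$$Cp^{(d-\delta)n}\,p^{-d(n-m)}\,p^{-(1-\e)(n-m)}\le Cp^{-(1+\delta-3\e)n}.$$
This is less than $p^{-(1+\e)n}$ for large $n$, which proves \eqref{diff}. $\Box$

\section{Magnifications of diffuse pairs}

In this section $(K,K')$ is diffuse, with constants $\e,\theta,R$, and $\gamma:=\e/2$. Let
$$P_r(x):=\frac r{\pi(r^2+x^2)}$$
be the Poisson kernel. The proof below extracts two-point measures from independent blocks of digits. A decomposition of this kind is used by Varj\'u [V] for Bernoulli convolutions.

\begin{lemma}\label{flat}
Let $\lambda_k$ be the convolution of $\nu^{s_k}_{0,N_k}$ with a finite positive measure, where $s_k>0$ and $N_k\to\infty$. Suppose that
\begin{equation}\label{growth}
\lambda_k\big(I(0,Y)\big)\le CY^{1+\gamma}\qquad\text{for all } k\text{ and } Y\ge1 .
\end{equation}
Then every vague limit of a subsequence of $(\lambda_k)$ is a multiple of Lebesgue measure.
\end{lemma}

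\noindent\textbf{Proof.} By \eqref{growth}, vague convergence extends to continuous test functions which are $O(x^{-2})$, and $P_Y*\lambda_k(0)\le CY^\gamma$ for $Y\ge1$. It suffices to prove that $\varphi*\lambda_k(0)\to0$ whenever $\widehat\varphi\in C_c^\infty(\R\setminus\{0\})$. Indeed, the Fourier transform of a limit is then supported at $0$. So the limit has a polynomial density, which is constant by \eqref{growth}.

Dilate everything by a fixed power $p^{n_0}$, and rename $s_k$. We may then assume that $\widehat\varphi(\xi)=\int\varphi(x)e^{-i\xi x}dx$ vanishes for $|\xi|\ge1/(R+1)$, and that $\lambda_k$ has the factor $\nu^{s_k}_{n_0,N_k}$. Choose $n_1<\dots<n_J$ in $\mathcal N$ with $n_{i-1}\le\e n_i$ for $1\le i\le J$, and put $\eta_i:=\nu^{s_k}_{n_{i-1},n_i}$. For large $k$, the measure $\eta_1*\dots*\eta_J$ is a factor of $\lambda_k$. The constants below do not depend on $k$, $J$ or $n_1,\dots,n_J$.

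\smallskip
\textbf{Step 1. Pairing the mass.} For $l\in\Z$, let $Q_l:=[l-\frac12,l+\frac12)$ and $E_l:=I(l,R)\setminus I(l,1)$. Call $Q_l$ \emph{rich} for $\eta_i$ if $\eta_i(Q_l)\ge4\theta^{-1}p^{-(1+\e)n_i}$. Let $\eta_i^*$ be the restriction of $\eta_i$ to the intervals which are not rich. If $Q_l$ is rich, \eqref{diff} gives
$$\eta_i(E_l)\ge\theta\,\eta_i\big(I(l,R)\big)-2p^{-(1+\e)n_i}\ge\tfrac\theta2\,\eta_i(Q_l).$$
Put $c_0:=\big(1+(4R+2)/\theta\big)^{-1}$ and
$$\eta_i':=c_0\sum_{Q_l\text{ rich}}\frac1{\eta_i(E_l)}\int_{Q_l}\int_{E_l}(\delta_x+\delta_y)\,d\eta_i(y)\,d\eta_i(x).$$
Each point lies in at most $2R+1$ of the sets $E_l$, so
$$c_0(\eta_i-\eta_i^*)\le\eta_i'\le\eta_i .$$
All the pairs which occur satisfy $\frac12\le|x-y|\le R+1$.

\smallskip
\textbf{Step 2. Cancellation.} Let $\chi$ be a convolution of $l\ge0$ such measures $\delta_x+\delta_y$. We claim that
\begin{equation}\label{cancel}
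|\varphi*\chi|\le C\rho^l\,P_1*\chi
\end{equation}
everywhere, for some $\rho<1$. After translating and normalizing, $\chi$ is a probability measure on $I(0,l(R+1))$, and $\widehat\chi(\xi)=\prod_{j=1}^l\cos(d_j\xi/2)$ with $\frac12\le d_j\le R+1$. On the support of $\widehat\varphi$, each factor has modulus at most some $\rho_0\in(0,1)$. So $\widehat\varphi\,\widehat\chi$ and its second derivative have $L^1$ norm at most $C(1+l)^2\rho_0^l$. This gives $|\varphi*\chi|\le C(1+l)^2\rho_0^lP_1$. Also $P_1\le C(1+l)^2P_1*\chi$. Hence \eqref{cancel} holds for any fixed $\rho\in(\rho_0,1)$.

Expand the convolution of the measures $\eta_i=(\eta_i-\eta_i')+\eta_i'$, and apply \eqref{cancel} to each term. With $\zeta_i:=(\eta_i-\eta_i')+\rho\eta_i'$, we obtain
$$|\varphi*\eta_1*\dots*\eta_J|\le C\,P_1*\zeta_1*\dots*\zeta_J .$$
By Step 1, $0\le\zeta_i\le\eta_i$ and $\zeta_i\le\vartheta\eta_i+\eta_i^*$, where $\vartheta:=1-c_0(1-\rho)<1$. By induction on $J$,
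$$\zeta_1*\dots*\zeta_J\le\vartheta^J\,\eta_1*\dots*\eta_J+\sum_{i=1}^J\eta_1*\dots*\eta_{i-1}*\eta_i^**\eta_{i+1}*\dots*\eta_J .$$

\smallskip
\textbf{Step 3. The remaining mass.} Put $Y_i:=p^{n_i}$. The probability measure $\eta_i$ is supported in $I(0,C'Y_i)$ for some constant $C'$, and $\eta_i^*$ gives mass at most $CY_i^{-1-\e}$ to each unit interval. So $P_1*\eta_i^*(x)\le CY_i^{-1-\e}$ for all $x$, and $P_1*\eta_i^*(x)\le CY_i^{-\e}x^{-2}$ for $|x|\ge2C'Y_i$. It follows that
$$P_1*\eta_i^*\le CY_i^{-\e}P_{Y_i}\le CY_i^{-\e}P_{Y_i}*\eta_i .$$
Insert this in Step 2 and convolve with the remaining factor of $\lambda_k$. For large $k$ we get
$$|\varphi*\lambda_k(0)|\le C\vartheta^JP_1*\lambda_k(0)+C\sum_{i=1}^JY_i^{-\e}P_{Y_i}*\lambda_k(0)\le C\vartheta^J+Cp^{-\gamma n_1}.$$
Since $J$ and $n_1$ can be taken arbitrarily large, the lemma follows. $\Box$

\section{Construction of recurrent sets}

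We show that the growth condition \eqref{growth}, once it holds at one small scale, propagates to all smaller scales.

\begin{proposition}\label{rec}
Every diffuse pair has a full recurrent compact set.
\end{proposition}

\noindent\textbf{Proof.} For $s\in(\frac12,2q)$ and $t\in\R$, put
$$\Phi(r)=\Phi_{s,t}(r):=r^{-\gamma}\,P_r*\mu_s(t).$$
Call $r>0$ a \emph{record} for $(s,t)$ if $\Phi(r)\ge\Phi(r')$ for all $r'\ge r$.

\smallskip
\textbf{Step 1. Small records.} Let $r_k\to0$ be records for points $(s_k,t_k)$. Choose $N_k$ with $Y_k:=p^{N_k}r_k\in[1,p)$. Let $\lambda_k$ be the image of $\mu_{s_k}$ under $x\mapsto p^{N_k}(x-t_k)$, normalized so that $P_{Y_k}*\lambda_k(0)=1$. The record property says that $P_Y*\lambda_k(0)\le(Y/Y_k)^\gamma$ for $Y\ge Y_k$, which gives \eqref{growth}. Also $\lambda_k$ has the factor $\nu^{s_kp^{N_k}}_{0,N_k-k_0}$ for a fixed integer $k_0$. By Lemma \ref{flat} and the normalization, $\lambda_k$ converges to Lebesgue measure.

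The kernels $\partial_YP_Y$, $1\le Y\le p$, are uniformly $O(x^{-2})$ and have integral zero. Therefore
$$\frac{r_k\Phi'(r_k)}{\Phi(r_k)}=-\gamma+Y_k\,\big(\partial_YP_Y|_{Y=Y_k}\big)*\lambda_k(0)\longrightarrow-\gamma .$$
The sequence was arbitrary. So there is $r_0>0$, independent of $(s,t)$, such that $\Phi'(r)<0$ at every record $r\le r_0$. All numbers slightly smaller than such a record are again records, and the records form a closed subset of $(0,\infty)$. Hence, if one $r\le r_0$ is a record for $(s,t)$, then so is every smaller positive number.

\smallskip
\textbf{Step 2. The set $\LL$.} Let
$$\mathcal O:=\Big\{(s,t)\in(\tfrac12,2q)\times\R\ \Big|\ \Phi(r_1)>\max_{r\ge r_0}\Phi(r)\text{ for some } r_1<r_0\Big\}.$$
This set is open, since $\Phi$ is continuous in $(s,t,r)$ and tends to zero uniformly as $r\to\infty$. For $(s,t)\in\mathcal O$, a maximum point of $\Phi$ on $[r_1,\infty)$ is a record below $r_0$. So all small $r$ are records.

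For each $s$ and $\mu_s$-almost every $t$, the differentiation theorem for measures gives $\liminf_{r\to0}\mu_s(I(t,r))/r>0$. Then $\Phi(r)\to\infty$ as $r\to0$, and $(s,t)\in\mathcal O$. By compactness, there are finitely many closed rectangles in $\mathcal O$ whose interiors project onto a cover of $[1,q]$. Their union $\LL$ is a full compact set.

\smallskip
\textbf{Step 3. Recurrence.} Fix $(s,t)\in\LL$, and apply Step 1 to the records $r_k=p^{-k}$. Choose $J$ with $s_k':=sp^kq^{-J}\in[1,q)$. Then $\lambda_k=\lambda_k'*\mu_{s_k'}$, where $\lambda_k'$ is carried by the points $p^k(x-sy-t)$, with $x,y$ as in \eqref{op} for $N=k$.

The $\mu_{s_k'}$ are probability measures on a fixed compact interval, so $\lambda_k'$ also satisfies \eqref{growth}. It has the factor $\nu^{s_k'}_{0,k-k_0}$. By Lemma \ref{flat}, its limits are multiples of Lebesgue measure. The multiple is $1$, because $\lambda_k$ converges to Lebesgue measure.

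Thus, for large $k$, the interior of the vertical side of each of our rectangles contains a number $p^k(t-x+sy)$. Choose a rectangle whose horizontal side has $s_k'$ in its interior. The corresponding operator \eqref{op} sends $(s,t)$ into $\LL^\circ$. $\Box$

\medskip
A \emph{homogeneous part} of an affine Cantor set is a homogeneous Cantor set whose maps $f_a$ are inverse branches of iterates of $\psi$.

\begin{lemma}\label{parts}
Let $K_0,K_0'$ be homogeneous parts of affine Cantor sets $K,K'$. Suppose that each of $(K_0,K_0')$ and $(K_0,-K_0')$ has a full recurrent compact set, for some power of the base of $K_0$. Then $K$ and $K'$ have stable intersection at every scale.
\end{lemma}

\noindent\textbf{Proof.} Let $s\ne0$, $x\in K$ and $y\in K'$. By mixing, there are inverse branches $g,g_1$ of iterates of the two expanding maps such that $g(K_0)\subset K$ and $g_1(K_0')\subset K'$ lie arbitrarily close to $x$ and $y$. Put $g':=sg_1+t$. If $g^{-1}\circ g'$ is decreasing, replace $K_0'$ by $-K_0'$ and $g_1(\cdot)$ by $g_1(-\,\cdot)$. The basin meets every vertical line, so for some $t$ the configuration of $(g,g')$ lies in it. A small perturbation of $K$ and $sK'+t$ changes the finitely many inverse branches involved only slightly. By Proposition \ref{MY}, these sets have stable intersection. Finally, $t\in g(K_0)-sg_1(K_0')$ is close to $x-sy$. $\Box$

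\begin{theorem}
Let $K$ be a homogeneous Cantor set. Let $K_u'$ be homogeneous Cantor sets with base $e^u$ and with digits of class $C^1$ in $u\in U$. Suppose that $HD(K)+HD(K_u')\ge D_0>1$ on the interval $U$. Then $K$ and $K_u'$ have stable intersection at every scale, for all $u$ outside a set of packing dimension at most $2-D_0$.
\end{theorem}

\noindent\textbf{Proof.} Apply Propositions \ref{typical} and \ref{rec} to the families $K_u'$ and $-K_u'$, and then Lemma \ref{parts}. $\Box$

\medskip
The next theorem solves Problem 1. Its first assertion involves no translation or rescaling.

\begin{theorem}
The region $\{(\alpha,\beta)\mid HD(C_\alpha)+HD(C_\beta)>1\}$ has an open and dense subset $\mathcal G$ of full Lebesgue measure such that, for $(\alpha,\beta)\in\mathcal G$:

{\rm i)} $C_\alpha$ and $C_\beta$ have stable intersection;

{\rm ii)} they have stable intersection at every scale, so $C_\alpha-sC_\beta$ is the closure of its interior for every $s\ne0$.

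\noindent Moreover, for every $\alpha$ and every $D_0\in(1,2)$, the set of $\beta$ with $(\alpha,\beta)\notin\mathcal G$ and $HD(C_\alpha)+HD(C_\beta)\ge D_0$ has packing dimension at most $2-D_0$.
\end{theorem}

\noindent\textbf{Proof.} Let $\mathcal G$ consist of the pairs in the region which have, for some power of the base of $C_\alpha$, a full recurrent compact set whose basin contains $(1,0)$. By Proposition \ref{MY}, $\mathcal G$ is open and (i) holds. Since $-C_\beta=C_\beta-1$, the map $(s,t)\mapsto(s,t-s)$ conjugates the operators of $(C_\alpha,-C_\beta)$ to those of $(C_\alpha,C_\beta)$. So Lemma \ref{parts} gives (ii).

Fix $\alpha$, and use the parameter $u=\log q$, where $q=2/(1-\beta)$. By Propositions \ref{typical} and \ref{rec}, outside a set of packing dimension at most $2-D_0$ there is a full recurrent compact set $\LL$. Write $p$ for the base used for $C_\alpha$. Discarding countably many $\beta$, we may assume $\log q/\log p\notin\mathbb Q$. We show that $(1,0)$ lies in the basin.

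Take $(s^*,t^*)\in\LL^\circ$, and let $N,J\to\infty$ with $p^Nq^{-J}\to s^*$. Put $x=1-p^{-N}$, $y=1-q^{-J}$ and $s=(x+p^{-N}t^*)/y$, so that $s\to1$. The operator \eqref{op} sends $(s,0)$ to $(sp^Nq^{-J},t^*)$, which eventually lies in $\LL^\circ$. Hence the open set of $s$ such that $(s,0)$ is in the basin is not empty. By irrationality it contains a number $p^{N'}q^{-J'}$ with $N',J'\ge1$. The operator with $x=y=0$ sends $(1,0)$ to $(p^{N'}q^{-J'},0)$, so $(1,0)$ is in the basin.

This proves the dimension bound. Since $2-D_0<1$, Fubini's theorem shows that $\mathcal G$ has full measure, and so it is dense. $\Box$

\medskip
We turn to Problem 2. The reduction to homogeneous parts follows Peres and Shmerkin [PS, Proposition 6].

\begin{theorem}
Fix two combinatorial types. Among the pairs $(K,K')$ of affine Cantor sets of these types with $HD(K)+HD(K')>1$, there is an open and dense subset of full Lebesgue measure whose elements have stable intersection at every scale.
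\end{theorem}

\noindent\textbf{Proof.} We first find a large homogeneous part of $K$. Let $d=HD(K)$. Consider the matrix whose $(i,j)$ entry is $\big|D\psi|_{K_i}\big|^{-d}$ if $\psi(K_i)\supset K_j$, and $0$ otherwise. It is primitive, and its spectral radius is $1$ by the dimension formula for affine Cantor sets. So, for large $n$, the inverse branches $f:K_1\to K_1$ of $\psi^n$ satisfy $\sum_f|Df|^d\ge c$. Their images are disjoint.

Group these branches according to their number of visits to each $K_i$. There are at most $(n+1)^r$ classes, and $Df$ is constant on each class. One class $\mathcal F$ satisfies $\#\mathcal F\cdot|Df|^d\ge c(n+1)^{-r}$. The compositions of two maps of $\mathcal F$ have a common positive slope. Since $|Df|$ is exponentially small in $n$, they define a homogeneous part whose dimension tends to $d$ as $n\to\infty$. The same itineraries define a homogeneous part of every affine Cantor set of this type, and its base and digits are smooth functions of the endpoints.

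Now take a pair with $HD(K)+HD(K')>1$. Choose in this way parts $K_0,K_0'$ such that $HD(K_0)+HD(K_0')\ge D_0>1$ throughout a ball around the pair. By Proposition \ref{MY}, the hypothesis of Lemma \ref{parts} defines an open subset of this ball.

Foliate the ball by the parallel segments along which $K$ is fixed and each interval $K_i'$ moves to $K_i'+iv$, $v\in\R$. The lengths $|K_i'|$ are constant. The derivative of $|\psi'(K_i')|$ with respect to $v$ is nonnegative, and it is positive if $\psi'(K_i')$ contains more than one of the intervals. Every closed itinerary visits such an index $i$, since otherwise its slope would be $\pm1$. So the logarithm $u$ of the base of $K_0'$ has positive derivative with respect to $v$, and can be used as the parameter. By Propositions \ref{typical} and \ref{rec}, our open subset has full measure in every segment. By Fubini's theorem it has full measure in the ball. Countably many such balls cover the region. $\Box$

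\begin{corollary}[the affine conjecture of Palis]
Among all pairs of affine Cantor sets of two given types, there is an open and dense set of full measure on which the following alternative holds. Either $K-sK'$ has measure zero for every $s$, or $K-sK'$ is the closure of its interior for every $s\ne0$.
\end{corollary}

\noindent\textbf{Proof.} The function $D$ is continuous. Along the segments of the last proof, no slope of $\psi'$ decreases in modulus and at least one increases. So $D$ is strictly decreasing there, by the Perron--Frobenius theorem. Hence $\{D=1\}$ is a closed null set. Apply (I) on $\{D<1\}$ and Theorem 3 on $\{D>1\}$. $\Box$

\medskip
Theorem 2 does not extend to all of $\Omega$. If $3<p<4$, then $(C_\alpha,C_\alpha)\in\Omega$, while $C_\alpha-C_\alpha$ is covered by $3^n$ intervals of length $2p^{-n}$ and has measure zero. Irrationality of $\log q/\log p$ is not sufficient either. The obstruction below is the resonance that Nazarov, Peres and Shmerkin [NPS] used to construct singular convolutions.

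\begin{proposition}
Suppose that the bases $p,q\ge3$ of $C_\alpha,C_\beta$ are integers and $\log q/\log p\notin\mathbb Q$. Then $C_\alpha$ and $sC_\beta+t$ do not have stable intersection for any $s\ne0$ and $t\in\R$. This applies to $(p,q)=(3,4)$, which gives a pair in $\Omega$.
\end{proposition}

\noindent\textbf{Proof.} We have $p^NC_\alpha\subset(p-1)\Z+[0,1]$ and $q^JC_\beta\subset(q-1)\Z+[0,1]$. So, for $s=\frac{(p-1)q^J}{(q-1)p^N}$,
$$C_\alpha-sC_\beta\subset\frac{p-1}{p^N}\Big(\Z+\Big[-\frac1{q-1},\ \frac1{p-1}\Big]\Big).$$
Since $p\ne q$, the interval on the right has length less than $1$. Therefore the complement of $C_\alpha-sC_\beta$ is $p^{1-N}$-dense. For every $N_0$, these values of $s$ with $N\ge N_0$ are dense in $(0,\infty)$. Hence the configurations $(s,t)$ without intersection are dense in $(0,\infty)\times\R$. The case $s<0$ follows from the symmetry of $C_\beta$. $\Box$

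\medskip
The diagonal example shows that the complement of $\mathcal G$ in $\Omega$ has dimension at least one. We do not know whether the bound $2-D_0$ on its sections can be lowered, and we end with that question.

\begin{openprob}
Does the exceptional set in Theorem 1 have Hausdorff dimension zero? Do the pairs in $\Omega$ without stable intersection form a set of Hausdorff dimension exactly one?
\end{openprob}

\section*{References}
\small

\hspace*{\parindent}[E] P. Erd\H os, \textit{On the smoothness properties of a family of Bernoulli convolutions}, Amer. J. Math. {\bf 62} (1940), 180--186.

[GLW] A. Gorodetski, A. Luna, W. Wood, \textit{On sums of ``small'' Cantor sets}, arXiv:2610.17005 (2026).

[HMP] B. Honary, C. G. Moreira, M. Pourbarat, \textit{Stable intersections of affine Cantor sets}, Bull. Braz. Math. Soc. {\bf 36} (2005), 363--378.

[K] J.-P. Kahane, \textit{Sur la distribution de certaines s\'eries al\'eatoires}, M\'em. Soc. Math. France {\bf 25} (1971), 119--122.

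[M] C. G. Moreira, \textit{Stable intersections of Cantor sets and homoclinic bifurcations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 13} (1996), 741--781.

[MY] C. G. Moreira, J.-C. Yoccoz, \textit{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. {\bf 154} (2001), 45--96.

[N] S. Newhouse, \textit{Nondensity of Axiom A(a) on $S^2$}, Proc. Sympos. Pure Math. {\bf 14} (1970), 191--202.

[NPS] F. Nazarov, Y. Peres, P. Shmerkin, \textit{Convolutions of Cantor measures without resonance}, Israel J. Math. {\bf 187} (2012), 93--116.

[P1] M. Pourbarat, \textit{Stable intersection of middle-$\alpha$ Cantor sets}, arXiv:1306.5879 (2013).

[P2] M. Pourbarat, \textit{Topological structure of the sum of two affine Cantor sets}, arXiv:2411.14861 (2024).

[Pa] J. Palis, \textit{Homoclinic orbits, hyperbolic dynamics and dimension of Cantor sets}, Contemp. Math. {\bf 58} (1987), 203--216.

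[PS] Y. Peres, P. Shmerkin, \textit{Resonance between Cantor sets}, Ergodic Theory Dynam. Systems {\bf 29} (2009), 201--221.

[PT] J. Palis, F. Takens, \textit{Hyperbolicity and sensitive chaotic dynamics at homoclinic bifurcations}, Cambridge Univ. Press, 1993.

[Sh] P. Shmerkin, \textit{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. {\bf 189} (2019), 319--391.

[So] B. Solomyak, \textit{On the measure of arithmetic sums of Cantor sets}, Indag. Math. {\bf 8} (1997), 133--141.

[SS] P. Shmerkin, B. Solomyak, \textit{Absolute continuity of self-similar measures, their projections and convolutions}, Trans. Amer. Math. Soc. {\bf 368} (2016), 5125--5151.

[T1] Y. Takahashi, \textit{Sums of two homogeneous Cantor sets}, arXiv:1710.10066 (2017).

[T2] Y. Takahashi, \textit{Sums of two self-similar Cantor sets}, arXiv:1808.05758 (2018).

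[V] P. P. Varj\'u, \textit{Absolute continuity of Bernoulli convolutions for algebraic parameters}, J. Amer. Math. Soc. {\bf 32} (2019), 351--397.

\end{document}
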